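\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[a4paper,margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\K}{\mathbb K}
\newcommand{\CM}{C^M}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cI}{\mathcal I}
\newcommand{\arc}{\mathrm{arc}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\setlist[enumerate]{label=\textup{(\roman*)},leftmargin=*,itemsep=3pt,topsep=5pt}
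\title[Closed ideals and the real Nullstellensatz]{Closed ideals and the real Nullstellensatz in smooth and Denjoy--Carleman classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove Bochnak's conjecture: a finitely generated ideal of $C^\infty$ functions on a manifold consists of all the functions vanishing on its zero set if and only if it is closed and real. The same holds in every strongly regular Denjoy--Carleman class. More generally, we determine all closed real ideals, finitely generated or not: they are the ideals defined by flatness along smooth arcs. For quasianalytic Denjoy--Carleman classes, whose local rings need not be Noetherian, we prove a Positivstellensatz with smooth sums of squares.

The proofs rest on Weierstrass preparation modulo flat functions, which becomes available at a generic point of an arbitrary closed set. It produces sum-of-squares identities along a dense open part of that set, and we show that such partial identities suffice.
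\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Rings of $C^\infty$ functions, and the Denjoy--Carleman rings $\CM$ inside them, lack the finiteness on which local analytic geometry is built. In the presence of flat functions this is classical \cite{Tougeron}. Belotto da Silva and Kiro \cite{BK} have recently shown that quasianalyticity is no remedy: certain quasianalytic classes contain principal ideals that are not closed, and so have non-Noetherian local rings in every dimension $d\geq2$. One is thus led to ask which geometric consequences of Noetherianity remain true without it, and whether closedness of an ideal is an adequate substitute. The first test is the Nullstellensatz.

For an ideal $I$ in a ring of real functions, let $Z(I)$ be its zero set, and let $\cI(Z)$ be the ideal of all functions of the ring that vanish on a set $Z$. One says that $I$ has the \emph{zero property} if $I=\cI(Z(I))$, and that $I$ is \emph{real} if
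\[
 w_1^2+\dots+w_r^2\in I\quad\Longrightarrow\quad w_1,\dots,w_r\in I .
\]
For real-analytic germs these two conditions are equivalent, by a theorem of Risler \cite{RislerAn}. In 1973 Bochnak \cite{Bochnak} conjectured that a finitely generated ideal of $C^\infty$ functions has the zero property if and only if it is closed and real, and he proved this for analytic generators. Risler \cite{RislerSmooth} settled the case of dimension two and some cases in dimension three. To our knowledge, the conjecture has remained open in every dimension $d\geq3$; see \cite{ABN14,Kondo}.

The classical proof of the real Nullstellensatz is an induction based on Weierstrass preparation. It cannot be applied directly here, because a smooth function may vanish on an arbitrary closed set, and its Taylor series at one point says nothing about nearby points. Our first result is that the conjecture is nevertheless true, and not only for $C^\infty$.

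\begin{theorem}\label{thm:bochnak}
Let $\cC$ be the class $C^\infty$ or a strongly regular Denjoy--Carleman class, and let $X$ be a manifold of class $\cC$, of any dimension. A finitely generated ideal $I\subset\cC(X)$ satisfies $I=\cI(Z(I))$ if and only if it is closed and real.
\end{theorem}

The mechanism behind Theorem~\ref{thm:bochnak} also gives a description of all closed real ideals (Theorem~\ref{thm:arcs}), and a Positivstellensatz for quasianalytic germs that does not require Noetherianity (Theorem~\ref{thm:qa}).

\begin{remark}\label{rem:method}
The method may be of use elsewhere. Given a closed set $Y$ and countably many smooth functions, we construct, at a Baire-generic point of $Y$, a ring of jets along $Y$ that contains these functions, is quasianalytic, and admits Weierstrass preparation in generic coordinates. This does not conflict with the failure of division and preparation in nonanalytic quasianalytic classes \cite{Childress,PR}, since we work modulo functions flat on $Y$.
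\end{remark}

\subsection{Closed real ideals}

Manifolds are second countable and without boundary. A function is \emph{flat} on a set if all its derivatives vanish there.

\subsubsection{The classes}
As in \cite{BK}, the factorial is kept outside the weight.

\begin{definition}\label{def:classes}
Let $M=(M_k)$ be increasing and logarithmically convex, with $M_0=1$. A smooth function $f$ is of class $\CM$ if, on each compact set, $|\partial^\alpha f|\leq AB^{|\alpha|}|\alpha|!M_{|\alpha|}$ for some $A,B>0$ and all $\alpha$. The class is \emph{strongly regular} if, for some $H\geq1$ and all $j,k\geq0$,
\begin{equation}\label{eq:regular}
 M_{j+k}\leq H^{j+k}M_jM_k,\qquad
 \sum_{i\geq k}\frac{M_i}{(i+1)M_{i+1}}\leq H\frac{M_k}{M_{k+1}} .
\end{equation}
\end{definition}

The Gevrey weights $M_k=k!^a$, $a>0$, are the basic examples. From now on $\cC$ denotes $C^\infty$ (the \emph{smooth case}) or a strongly regular class $\CM$ (the \emph{Denjoy--Carleman case}).

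\subsubsection{Closedness}
Write $\widehat u_a$ for the Taylor series of $u$ at $a$, in any chart. For an ideal $I\subset\cC(X)$, let $\widehat I_a$ be the ideal of formal power series generated by the $\widehat g_a$, $g\in I$.

\begin{definition}\label{def:closed}
The ideal $I$ is \emph{closed} if it contains every $u\in\cC(X)$ such that $\widehat u_a\in\widehat I_a$ for all $a\in X$.
\end{definition}

\begin{remark}
This is the global form of the notion used for germs in \cite[\S1.2]{BK}. In the smooth case, Whitney's spectral theorem \cite{Whitney} says that it is equivalent to closedness in the $C^\infty$ topology, which is the hypothesis in Bochnak's conjecture. In the Denjoy--Carleman case we use Definition~\ref{def:closed} as it stands; for spectral synthesis in such classes, see \cite{CC97}. There, closedness is a restriction even for polynomial generators \cite{Thilliez}.
\end{remark}

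\subsubsection{The arc theorem}
Finite generation cannot be dropped from Theorem~\ref{thm:bochnak}: the functions flat at a given point form a closed real ideal without the zero property. The general statement is obtained by replacing points with arcs. An \emph{arc} is a smooth germ $c:(\R,0)\to X$, possibly constant, and $u$ is \emph{flat along $c$} if $u\circ c$ is flat at $0$. Put
\[
 I^{\arc}=\{u\in\cC(X):\ u\text{ is flat along every arc along which all }g\in I\text{ are flat}\}.
\]

\begin{theorem}[Nullstellensatz for closed ideals]\label{thm:arcs}
For every ideal $I\subset\cC(X)$, the ideal $I^{\arc}$ is the smallest closed real ideal containing $I$. In particular, $I$ is closed and real if and only if $I=I^{\arc}$.
\end{theorem}

Before describing the proofs, we draw some consequences. Call $I$ a \emph{{\L}ojasiewicz ideal} if every point has a neighbourhood on which some $g\in I$ satisfies $|g|\geq c\min\{1,\dist(\cdot,Z(I))\}^N$, with $c,N>0$ and a Riemannian distance.

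\begin{corollary}\label{cor:convex}
\leavevmode
\begin{enumerate}
\item Every closed real ideal $I\subset\cC(X)$ is convex: if $u\in\cC(X)$, $g\in I$ and $|u|\leq|g|$, then $u\in I$.
\item If $I$ is a {\L}ojasiewicz ideal, then $\cI(Z(I))$ is the smallest closed real ideal containing $I$.
\item An ideal of $C^\infty(U)$, $U\subset\R^d$ open, generated by finitely many functions of a quasianalytic class has the zero property if and only if it is real.
\end{enumerate}
\end{corollary}
\begin{proof}
In (i), $u\in I^{\arc}=I$. In (ii), if $I$ is flat along $c$, then $\dist(c(t),Z(I))=O(t^k)$ for all $k$, so every element of $\cI(Z(I))$ is flat along $c$. Constant arcs give the reverse inclusion, and so $I^{\arc}=\cI(Z(I))$. The ideal in (iii) is closed by \cite[Theorem~1.1]{BM}, and Theorem~\ref{thm:bochnak} applies.
\end{proof}

The proofs of Theorems~\ref{thm:bochnak} and~\ref{thm:arcs} have two main ingredients: Proposition~\ref{prop:generic} and Lemma~\ref{lem:exclusion}. Suppose that $I$ is closed and real, and that $u\notin I$. We do not try to write down an identity $u^{2m}+\sum w_i^2\in I$ on the whole of $X$. Instead we look only at the closure $Y$ of the set where $\widehat u_a\notin\widehat I_a$.

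Nothing is known about the geometry of $Y$. However, a piece of $Y$ lies in a submanifold of least possible dimension, and jets along that piece are power series in the normal variables with smooth coefficients. At a generic point of $Y$, the classical induction can be run on such series (Proposition~\ref{prop:signs}). It yields either an arc separating $u$ from $I$, or an identity $u^{2m}+\sum w_i^2\in\widehat I_b$ at all nearby points $b$ of $Y$.

The second possibility gives no information on the rest of $Z(I)$. But $u$ already belongs formally to $I$ outside $Y$, so after multiplication by $u^2$ the identity holds formally at \emph{all} nearby points. Closedness and reality then give a contradiction (Lemma~\ref{lem:exclusion}). This proves Theorem~\ref{thm:arcs}. When $I$ is finitely generated, a flat function on $Y$ rules out the first possibility too, and Theorem~\ref{thm:bochnak} follows.

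\subsection{Quasianalytic germs}

Let $\mathcal R$ be a polynomially bounded o-minimal expansion of the real field with $C^\infty$ cell decomposition. The main example is the structure $\R_M$ generated by a quasianalytic Denjoy--Carleman class \cite{RSW}, in which all germs of the class are definable. For definable functions, quasianalyticity takes the place of Baire's theorem, and the partial identities can be assembled into a single one.

\begin{theorem}[Positivstellensatz]\label{thm:qa}
Let $u,p_1,\dots,p_r$ be smooth germs at $0\in\R^d$, definable in $\mathcal R$. Then $u$ vanishes on the germ of $\{p_1\geq0,\dots,p_r\geq0\}$ if and only if there are $m\geq1$ and finite sums of squares $\sigma_\epsilon$ of smooth germs such that
\[
 u^{2m}+\sum_{\epsilon\in\{0,1\}^r}\sigma_\epsilon\,p_1^{\epsilon_1}\cdots p_r^{\epsilon_r}=0 .
\]
\end{theorem}

\begin{corollary}\label{cor:qa}
Let $\CM$ be a quasianalytic Denjoy--Carleman class, for instance one of the non-Noetherian classes of \cite{BK}, and let $f,u,g_1,\dots,g_s\in\CM_0(\R^d)$.
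\begin{enumerate}
\item The germ $u$ vanishes on $\{g_1=\dots=g_s=0\}$ if and only if $u^{2m}+\sum w_i^2=\sum h_jg_j$ for some $m\geq1$ and some smooth germs $w_i,h_j$.
\item If $f\geq0$, there is a smooth germ $h$, not flat at $0$, such that $h^2f$ is a finite sum of squares of smooth germs.
\end{enumerate}
\end{corollary}
\begin{proof}
For (i), take $p_1=-\sum g_j^2$. For (ii), assume $f\neq0$ and take $u=f$, $p_1=-f$. Then $\sigma_1f=f^{2m}+\sigma_0\geq f^{2m}$. Since $f$ is not flat, neither is $\sigma_1$, and $h=\sigma_1$ works.
\end{proof}

\begin{remark}
We do not prove that the squares can be chosen in the quasianalytic class itself. Our argument uses flat functions, and leaves that question open.
\end{remark}

\subsection{Relation to earlier work}

For ideals with analytic generators, Bochnak's theorem \cite{Bochnak} was complemented by Adkins and Leahy \cite{AL}, who showed that $\cI(Z(I))$ is the closure of the real radical of $I$. Kondo \cite{Kondo} treated {\L}ojasiewicz ideals in dimension two, by repeatedly taking real radicals and closures. Corollary~\ref{cor:convex}(ii) identifies $\cI(Z(I))$ in all dimensions, but gives no bound on the number of repetitions.

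Acquistapace, Broglia and Nicoara \cite{ABN14} proved a modified form of Bochnak's conjecture, in which reality is replaced by the stronger requirement that the ideal be convex and radical; see \cite{ABN16} for Denjoy--Carleman classes. The passage from sums of squares to inequalities was missing, and is supplied by Corollary~\ref{cor:convex}(i). For quasianalytic germs, Nowak \cite{Nowak} obtained a Nullstellensatz in terms of inequalities, or equivalently of \emph{formal} sums of squares. Theorem~\ref{thm:qa} gives identities between functions.

Several tools are classical. The proof of Proposition~\ref{prop:signs} follows the usual derivation of the Artin--Lang property from Weierstrass preparation and Tarski's theorem; compare \cite{RislerAn}. Axiomatic families of power series rings with Weierstrass division were studied by Denef and Lipshitz \cite{DL}. Generic points of zero sets also appear in Tougeron's work on {\L}ojasiewicz ideals \cite[Chapter~V]{Tougeron}. Lemma~\ref{lem:cell-extension} is a form of Hestenes's lemma, which is used along quasianalytic strata in \cite{BM}.

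\subsection*{The appendix}
Two lemmas that adapt standard estimates are proved in Appendix~\ref{app:aux}, so that the main text contains only the steps specific to the problem.

\section{Preparation and sign conditions}\label{sec:signs}

\subsection{Jets and normal series}
The class $\cC$ is closed under products, composition, differentiation and division by a coordinate. It satisfies the inverse function theorem and contains cutoff functions. In the Denjoy--Carleman case put $h_M(t)=\inf_kt^kM_k$. By \eqref{eq:regular} and Taylor's formula,
\begin{equation}\label{eq:hM}
 h_M(t)\leq h_M(Ht)^2,\qquad |f(z)|\leq Ah_M(B|z|)\ \text{ near $0$, if $f\in\CM$ is flat at $0$},
\end{equation}
where $A,B$ depend on $f$. For a family $(F^\alpha)_{\alpha\in\N^d}$ of functions on a compact set $E\subset\R^d$, write
\[
 R_k^\alpha(a,b)=F^\alpha(b)-\sum_{|\alpha+\beta|\leq k}F^{\alpha+\beta}(a)\frac{(b-a)^\beta}{\beta!}\qquad(|\alpha|\leq k).
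\]
We use Whitney's extension theorem \cite[Chapter~IV]{Tougeron} and its strongly regular version \cite{Bruna,CC94}.

\begin{theorem}[Extension]\label{thm:extension}
Suppose that $|F^\alpha|\leq|\alpha|!\,C_{|\alpha|}$ and $|R^\alpha_k(a,b)|\leq|\alpha|!\,C_{k+1}|b-a|^{k+1-|\alpha|}$ on $E$, for some constants $C_k$, of the form $C_k=AB^kM_k$ in the Denjoy--Carleman case. Then there is $f\in\cC(\R^d)$ with $\partial^\alpha f=F^\alpha$ on $E$ for all $\alpha$.
\end{theorem}

For $O\subset\R^e$ open, let $\cF_l(O)$ be the set of series
\[
 F=\sum_{\beta\in\N^l}F_\beta(y)x^\beta,\qquad F_\beta\in C^\infty(O).
\]
In the Denjoy--Carleman case we require $|\partial^\gamma F_\beta|\leq AB^{|\beta|+|\gamma|}\gamma!M_{|\beta|+|\gamma|}$ on each compact subset of $O$. The \emph{normal series} of a function $f(y,x)$ is $\sum_\beta\partial_x^\beta f(y,0)x^\beta/\beta!$. By Taylor's formula on a compact cube and Theorem~\ref{thm:extension}, the elements of $\cF_l(O)$ are, locally on $O$, exactly the normal series of functions of class $\cC$. For $e=0$ we write $\cF_l$; this is the ring of Taylor series of germs of class $\cC$ at $0\in\R^l$.

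\begin{lemma}[Operations with parameters]\label{lem:operations}
\leavevmode
\begin{enumerate}
\item $\cF_l(O)$ is a ring containing $\cF_{l-1}(O)$. It is stable under invertible linear changes of $x$, and under deletion of the terms of degree less than a given $k$.
\item If $F\in\cF_l(O)$ and $F_0>0$ on $O$, then $F^{1/2},F^{-1}\in\cF_l(O)$.
\item Suppose that $F\in\cF_l(O)$ has no term of degree less than $k$, and that the coefficient of $x_l^k$ has no zero on $O$. Then
\[
 F=V\cdot(x_l^k+a_1x_l^{k-1}+\dots+a_k),
\]
where $V\in\cF_l(O)$, $V_0$ has no zero, and $a_j\in\cF_{l-1}(O)$.
\end{enumerate}
Each coefficient of the series so produced is obtained from finitely many coefficients of the data by rational operations and a square root.
\end{lemma}

The proof is in Appendix~\ref{app:preparation}. In (iii) the degree of the polynomial equals the order of $F$. This is why no regularity is lost; compare \cite{CC97}.

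\subsection{Preparation families and test fields}
In the rest of this section, either $K=\R$ and $\cA_l=\cF_l$, or $K$ is any real closed field and $\cA_l=K[[x_1,\dots,x_l]]$. In both situations, a series with positive constant term is the square of a unit of $\cA_l$. Also, a series of order at least $j$ is a combination, with coefficients in $\cA_l$, of the monomials of degree $j$.

\begin{definition}\label{def:family}
A \emph{preparation family} is a chain of subrings $B_0\subset\dots\subset B_n$, with $\Q[x_1,\dots,x_l]\subset B_l\subset\cA_l$, such that:
\begin{enumerate}
\item $B_l$ is invariant under $GL_l(\Q)$;
\item if $f\in B_l$ and $f(0)>0$, then $f^{1/2},f^{-1}\in B_l$;
\item if $l\geq1$ and $f\in B_l$ has order $k$ and contains the monomial $x_l^k$, then $f=v\cdot(x_l^k+a_1x_l^{k-1}+\dots+a_k)$ with $v\in B_l$, $v(0)\neq0$ and $a_j\in B_{l-1}$.
\end{enumerate}
\end{definition}

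In (iii) the polynomial has order $k$, so $a_j$ has order at least $j$.

\begin{definition}\label{def:test}
A \emph{test field} is a real closed extension $\K$ of $K$, with an element $\rho>0$ smaller than every positive element of $K$, and with the following evaluation maps. For each $\xi\in\K^l$ such that $|\xi|\leq C\rho$ for some $C\in K$, we are given a $K$-algebra homomorphism $\cA_l\to\K$, $f\mapsto f(\xi)$, sending $x_i$ to $\xi_i$. These maps are compatible with the inclusions $\cA_{l-1}\subset\cA_l$ and with linear changes of variables. The point $\xi$ is \emph{admissible} if $\xi=0$ or $c\rho\leq|\xi|\leq C\rho$ for some positive $c,C\in K$.
\end{definition}

We need two test fields. The \emph{Puiseux field} is the field of formal Puiseux series in $t$ over $K$, with $\rho=t$ and evaluation by substitution.

The \emph{asymptotic field} is defined for $K=\R$ and $\cA_l=\cF_l$. Let ${}^*\R$ be an ultrapower of $\R$ along a free ultrafilter on $\N$, and let $\rho$ be the class of $(2^{-\nu})_\nu$. Call $\varepsilon\in{}^*\R$ \emph{negligible} if
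\[
 \begin{cases}
 |\varepsilon|\leq\rho^k\text{ for all }k\in\N&\text{in the smooth case},\\
 |\varepsilon|\leq h_M(B\rho)\text{ for some real }B>0&\text{in the Denjoy--Carleman case}.
 \end{cases}
\]
The negligible elements form a nonzero convex additive group $\mathfrak n$, which does not contain $\rho$. It is stable under $\varepsilon\mapsto|\varepsilon|^{1/2}$, by \eqref{eq:hM}. Hence
\[
 \mathcal O=\{c\in{}^*\R:\ |c\varepsilon|\leq1\text{ for all }\varepsilon\in\mathfrak n\}
\]
is a convex subring with maximal ideal $\mathfrak n$, and $\K=\mathcal O/\mathfrak n$ is real closed. To evaluate $f\in\cF_l$ at $\xi$, evaluate a function of class $\cC$ with Taylor series $f$ at a lift of $\xi$, and reduce modulo $\mathfrak n$. The result does not depend on the lift, because the function is Lipschitz. It does not depend on the function, because flat functions take negligible values.

\subsection{Realizing sign conditions}

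\begin{proposition}\label{prop:signs}
Let $(B_l)_{l\leq n}$ be a preparation family, $\K$ a test field, and $\alpha:B_n\to R$ a ring homomorphism into a real closed field. For any $f_1,\dots,f_s\in B_n$ there is an admissible $\xi\in\K^n$ such that
\[
 \sgn f_i(\xi)=\sgn\alpha(f_i)\qquad(1\leq i\leq s).
\]
\end{proposition}

\begin{proof}
If $v\in B_n$ and $v(0)\neq0$, then $v$ or $-v$ is the square of a unit of $B_n$. Thus $\alpha(v)$ and every $v(\xi)$ have the sign of $v(0)$. This settles the case $n=0$, and we proceed by induction.

Discard the $f_i$ that are zero. After a change of variables in $GL_n(\Q)$, each $f_i$ has order $k_i$ and contains $x_n^{k_i}$. Removing units, we may assume that
\[
 f_i=P_i(a,x_n)=x_n^{k_i}+\sum_{j=1}^{k_i}a_{ij}x_n^{k_i-j},\qquad a=(a_{ij}),\quad a_{ij}\in B_{n-1}.
\]
Put $s_i=\sgn\alpha(f_i)$ and consider the statement
\[
 \exists T\quad\sgn P_i(a,T)=s_i\quad(1\leq i\leq s).
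\]
By Tarski's theorem, its truth for a tuple $a$ in any real closed field depends only on the signs at $a$ of finitely many integer polynomials $q_\lambda$. It is true in $R$ for the tuple $\alpha(a)$. The induction hypothesis, applied to the series $q_\lambda(a)\in B_{n-1}$, gives an admissible $\xi'\in\K^{n-1}$ such that it is true in $\K$ for the tuple $a(\xi')$. Let $\theta\in\K$ be a witness.

It remains to control $\theta$. For $f\in\cA_{n-1}$, the series $|f(0)|+1\pm f$ are squares, so $|f(\xi')|\leq|f(0)|+1$. Since $a_{ij}$ has order at least $j$, it follows that $|a_{ij}(\xi')|\leq C|\xi'|^j$ with $C\in K$. Therefore all roots in $\K$ of the polynomials $P_i(a(\xi'),T)$ are bounded by $C'|\xi'|$, with $C'\in K$.

If $\xi'=0$, these polynomials are powers of $T$, and we replace $\theta$ by $\rho\sgn\theta$. Otherwise choose $C_1\in K$ with $C_1\rho>C'|\xi'|$, and replace $\theta$ by $C_1\rho\sgn\theta$ if $|\theta|>C_1\rho$. No sign changes in either case, and $\xi=(\xi',\theta)$ is admissible.
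\end{proof}

The \emph{preordering} generated by a subset $\mathcal P$ of a ring is the set of finite sums of terms $w^2p_1\cdots p_k$, with $k\geq0$ and $p_i\in\mathcal P$.

\begin{corollary}\label{cor:alternative}
Let $(B_l)_{l\leq n}$ be a preparation family, $u\in B_n$ and $\mathcal P\subset B_n$. At least one of the following holds.
\begin{enumerate}
\item $u^{2m}+\tau=0$ for some $m\geq1$ and some $\tau$ in the preordering of $B_n$ generated by $\mathcal P$.
\item For every test field $\K$ and every finite $\mathcal P_0\subset\mathcal P$, there is an admissible $\xi\in\K^n$ with $u(\xi)\neq0$ and $p(\xi)\geq0$ for all $p\in\mathcal P_0$.
\end{enumerate}
\end{corollary}
\begin{proof}
If (i) fails, the abstract Positivstellensatz, valid in any commutative ring \cite[Proposition~4.4.1]{BCR}, gives a homomorphism $\alpha$ from $B_n$ to a real closed field with $\alpha(u)\neq0$ and $\alpha(p)\geq0$ for all $p\in\mathcal P$. Apply Proposition~\ref{prop:signs}.
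\end{proof}

\section{Generic points of a closed set}\label{sec:generic}

In coordinates $(y,x)\in\R^e\times\R^n$, write $f^\flat\in\cF_n$ for the Taylor series at $0$ of $x\mapsto f(0,x)$.

\begin{proposition}[The generic alternative]\label{prop:generic}
Let $Y\subset X$ be closed and nonempty, and let $u,g_1,g_2,\dots\in\cC(X)$. There are a point $a\in Y$ and coordinates $(y,x)\in\R^e\times\R^n$ of class $\cC$, centred at $a$, such that $Y\subset\{x=0\}$ near $a$ and at least one of the following holds.
\begin{enumerate}[label=\textup{(\Alph*)}]
\item There are $m\geq1$ and finitely many functions $w_i,h_j$ of class $\cC$ near $a$ such that
\[
 u^{2m}+\sum_iw_i^2-\sum_jh_jg_j
\]
is flat at every point of $Y$ near $a$.
\item For every $s$ and every test field $\K$, there is an admissible $\xi\in\K^n$ with $u^\flat(\xi)\neq0$ and $g_1^\flat(\xi)=\dots=g_s^\flat(\xi)=0$.
\end{enumerate}
\end{proposition}

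\begin{proof}
\emph{A minimal submanifold.}
Consider the charts $(y,x):\Omega\to Q\times Q'\subset\R^e\times\R^n$ of class $\cC$, onto a product of open boxes, such that $\emptyset\neq Y\cap\Omega\subset\{x=0\}$. They exist, since we allow $n=0$. Choose one with $e$ least, and identify $Y\cap\Omega$ with a relatively closed subset $Y_0$ of $Q$. We claim that, for $O\subset Q$ open,
\begin{equation}\label{eq:minimal}
 f\in\cC(O),\quad f=0\text{ on }Y_0\cap O\quad\Longrightarrow\quad f\text{ is flat on }Y_0\cap O .
\end{equation}
Indeed, if $df$ were nonzero at a point of $Y_0\cap O$, we could use $f$ as one of the coordinates $y$ there and obtain a chart with smaller $e$. So the first derivatives of $f$ vanish on $Y_0\cap O$, and \eqref{eq:minimal} follows by iteration.

\smallskip\noindent\emph{A countable family.}
Let $\mathcal G$ be the smallest set of triples $(l,O,F)$, with $0\leq l\leq n$, $O\subset Q$ an open box with rational vertices and $F\in\cF_l(O)$, that has the following two properties.
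\begin{itemize}
\item For every such $O$, it contains the polynomials in $x$ with rational coefficients and the normal series of $u,g_1,g_2,\dots$.
\item It is closed under restriction to smaller rational boxes, ring operations, the inclusions $\cF_{l-1}(O)\subset\cF_l(O)$, the action of $GL_l(\Q)$, deletion of the terms of degree less than $k$, and the operations (ii) and (iii) of Lemma~\ref{lem:operations} whenever they apply.
\end{itemize}
The set $\mathcal G$ is countable. For each of its members, the set
\[
 Z_F=\{y\in Y_0\cap O:\ F_\beta(y)=0\text{ for all }\beta\}
\]
is closed in $Y_0\cap O$. The points of $Z_F$ that are not interior to it, relative to $Y_0$, form a nowhere dense subset of $Y_0$. Since $Y_0$ is locally compact, Baire's theorem gives a point $a\in Y_0$ outside all these nowhere dense sets. Thus, for $(l,O,F)\in\mathcal G$ with $a\in O$,
\begin{equation}\label{eq:generic}
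 F(a,\cdot)=0\quad\Longrightarrow\quad F(y,\cdot)=0\ \text{ for all $y\in Y_0$ near $a$}.
\end{equation}

\smallskip\noindent\emph{The preparation family.}
Put
\[
 B_l=\{F(a,\cdot):\ (l,O,F)\in\mathcal G,\ a\in O\}\subset\cF_l .
\]
These are rings, and they satisfy Definition~\ref{def:family}(i). To check (ii), shrink $O$ around $a$ so that $F_0>0$ on $O$. To check (iii), suppose that $F(a,\cdot)$ has order $k$ and contains $x_l^k$. Delete from $F$ its terms of degree less than $k$, which does not change $F(a,\cdot)$. Then shrink $O$ so that the coefficient of $x_l^k$ has no zero, and apply Lemma~\ref{lem:operations}(iii).

\smallskip\noindent\emph{Conclusion.}
Centre the coordinates at $a$, and apply Corollary~\ref{cor:alternative} to $u^\flat$ and $\mathcal P=\{\pm g_j^\flat:j\geq1\}$. Its second alternative is (B). Its first gives an identity
\[
 (u^\flat)^{2m}+\sum_iW_i(a,\cdot)^2-\sum_jH_j(a,\cdot)g_j^\flat=0,
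\]
where the $W_i,H_j$ are finitely many series from $\mathcal G$, which we may take on a common box. By Theorem~\ref{thm:extension} they are, near $a$, the normal series of functions $w_i,h_j$ of class $\cC$. The normal series $F$ of $u^{2m}+\sum w_i^2-\sum h_jg_j$, on a small rational box, belongs to $\mathcal G$ and satisfies $F(a,\cdot)=0$. By \eqref{eq:generic}, all its coefficients vanish on one neighbourhood of $a$ in $Y_0$. By \eqref{eq:minimal}, they are flat there. This is (A).
\end{proof}

\section{Closed real ideals}\label{sec:closed}

For an ideal $I\subset\cC(X)$ and $u\in\cC(X)$, put
\[
 Y(u,I)=\overline{\{a\in X:\ \widehat u_a\notin\widehat I_a\}}.
\]
If $I$ is closed, then $u\in I$ if and only if $Y(u,I)$ is empty.

\begin{lemma}\label{lem:exclusion}
Suppose that $I$ is closed and real, that $Y=Y(u,I)$ is nonempty, and that $g_1,g_2,\dots\in I$. Then alternative \textup{(A)} of Proposition~\ref{prop:generic} does not hold at any $a\in Y$.
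\end{lemma}

\begin{proof}
Suppose that $u^{2m}+\sum w_i^2-\sum h_jg_j$ is defined on an open neighbourhood $V$ of $a$ and flat on $Y\cap V$. Choose $\chi\in\cC(X)$ with compact support in $V$ and equal to $1$ near $a$. Put
\[
 F=\chi^2u^2\Bigl(u^{2m}+\sum_iw_i^2\Bigr)=(\chi u^{m+1})^2+\sum_i(\chi uw_i)^2\in\cC(X).
\]
Then $\widehat F_b\in\widehat I_b$ for every $b\in X$. For $b\notin V$ the series is zero. For $b\in Y\cap V$ this follows from the assumed identity. For $b\in V\setminus Y$ it follows from $\widehat u_b\in\widehat I_b$.

As $I$ is closed, $F\in I$. As $I$ is real, $\chi u^{m+1}\in I$, and so $(\chi u)^{m+1}\in I$. Real ideals are radical, so $\chi u\in I$. Hence $\widehat u_b\in\widehat I_b$ for all $b$ near $a$, which contradicts $a\in Y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:arcs}]
For an arc $c$, the functions flat along $c$ form the kernel of a homomorphism $\cC(X)\to\R[[t]]$ that factors through the Taylor expansion at $c(0)$. This kernel is closed and real, and both properties pass to intersections. So $I^{\arc}$ is a closed real ideal containing $I$. Since $I\mapsto I^{\arc}$ is monotone, it suffices to prove that $I^{\arc}\subset I$ when $I$ is closed and real.

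Let $u\notin I$, so that $Y=Y(u,I)$ is nonempty. The space $C^\infty(X)$ is separable and metrizable, so there is a sequence $g_1,g_2,\dots$ in $I$ that is dense in $I$ for the $C^\infty$ topology. Apply Proposition~\ref{prop:generic}. By Lemma~\ref{lem:exclusion}, alternative (B) holds.

Choose $s$ so that $g_1^\flat,\dots,g_s^\flat$ generate the same ideal of $\R[[x]]$ as all the $g_j^\flat$, and use (B) with the Puiseux field. After replacing $t$ by a power of $t$, we obtain $\xi\in(t\R[[t]])^n$ with $u^\flat(\xi)\neq0$ and $g_j^\flat(\xi)=0$ for all $j$. By Borel's theorem there is an arc $c$ with Taylor series $(0,\xi)$. Each Taylor coefficient of $g\circ c$ depends continuously on $g$, so every $g\in I$ is flat along $c$. But $u$ is not, and hence $u\notin I^{\arc}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:bochnak}]
The ideal $\cI(Z)$ of any set $Z$ is closed and real. Conversely, let $I=(g_1,\dots,g_s)$ be closed and real, and let $u$ vanish on $Z(I)$. Suppose that $Y=Y(u,I)$ is nonempty. Apply Proposition~\ref{prop:generic}, with $g_j=0$ for $j>s$. By Lemma~\ref{lem:exclusion}, alternative (B) holds. This time we use the asymptotic field.

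If the point $\xi$ given by (B) is $0$, then $a\in Z(I)$ and $u(a)\neq0$, which is impossible. So $\xi$ is represented by a sequence $x_\nu\in\R^n$ with $|x_\nu|\asymp2^{-\nu}$, along which the $g_j(0,x_\nu)$ are negligible and $u(0,x_\nu)$ is not. Since $\mathfrak n$ is nonzero, convex and stable under roots, there is a positive negligible element $(\varepsilon_\nu)$ such that
\begin{equation}\label{eq:sequence}
 \sum_j|g_j(0,x_\nu)|\leq\varepsilon_\nu^3,\qquad|u(0,x_\nu)|\geq\varepsilon_\nu>0
\end{equation}
for a set of indices in the ultrafilter. Pass to a subsequence, and renumber, so that \eqref{eq:sequence} holds for all $\nu$, that $0<|x_{\nu+1}|\leq|x_\nu|/2$, and that
\[
 \varepsilon_\nu\leq|x_\nu|^\nu\quad\text{(smooth case)},\qquad
 \varepsilon_\nu\leq h_M(B|x_\nu|)\quad\text{(Denjoy--Carleman case)},
\]
for a fixed $B$.

On the compact set $\{0\}\cup\{x_\nu:\nu\geq1\}$, define $F^0(x_\nu)=\varepsilon_\nu$, $F^0(0)=0$, and $F^\alpha=0$ for $\alpha\neq0$. Distinct points $b,b'$ of this set satisfy $\max\{|b|,|b'|\}\leq2|b-b'|$. Hence $|F^0(b)-F^0(b')|\leq C_{k+1}|b-b'|^{k+1}$ for every $k$, with $C_k=(2B)^kM_k$ in the Denjoy--Carleman case. Theorem~\ref{thm:extension} gives $\phi\in\cC(\R^n)$, flat at $0$, with $\phi(x_\nu)=\varepsilon_\nu$.

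Let $\chi\in\cC(X)$ equal $1$ near $a$ and have compact support in a part of the chart where $Y\subset\{x=0\}$. The function $v=\chi\,\phi(x)\,u$ is flat on $Y$, and $\widehat v_b\in\widehat I_b$ for $b\notin Y$. Since $I$ is closed, $v\in I$. Therefore $|v|\leq C\sum|g_j|$ near $a$. By \eqref{eq:sequence} this gives $\varepsilon_\nu^2\leq C\varepsilon_\nu^3$ for large $\nu$, which is absurd because $\varepsilon_\nu\to0$. Thus $Y$ is empty, and $u\in I$.
\end{proof}

\section{The Positivstellensatz for quasianalytic germs}\label{sec:qa}

In this section $\cC=C^\infty$, and ``definable'' means definable in $\mathcal R$ with real parameters. We use cell decomposition and the dimension theory of definable sets, together with three known facts.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item A smooth definable function on a connected open set vanishes identically if it is flat at one point \cite{Miller}.
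\item If $f,g$ are continuous and definable on a compact definable set, and $f$ vanishes wherever $g$ does, then $|f|^N\leq C|g|$ for some $C,N$ \cite[4.14]{DM}.
\item A smooth function flat on a closed set $E$ is a product of two smooth functions flat on $E$ \cite[Chapter~V, Lemma~2.4]{Tougeron}. It is therefore a difference of squares of two such functions.
\end{enumerate}

The identity in Theorem~\ref{thm:qa} clearly implies the vanishing of $u$, so we prove the converse. Choose closed cubes $D,D'$ centred at $0$, with $D\subset U:=\operatorname{int}D'$, such that $u$ and the $p_i$ are smooth and definable near $D'$ and the hypothesis holds on $D'$. By (F2),
\begin{equation}\label{eq:loj}
 |u|^N\leq C\sum_i\max\{-p_i,0\}\qquad\text{on }D'.
\end{equation}

\subsection{Identities along cells}
A \emph{graph} of dimension $e$ is a set $S\subset D$ which, after a permutation of the coordinates, has the form $\{(y,\theta(y)):y\in O\}$, with $O\subset\R^e$ open and definable and $\theta$ smooth and definable. Every $C^\infty$ cell in $D$ is a graph. Put $n=d-e$. The normal series of $f$ along $S$ is that of $f(y,\theta(y)+x)$, and we denote it by $\widehat f\in\cF_n(O)$. A series is \emph{definable} if each of its coefficients is. We call $S$ \emph{good} if
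\begin{equation}\label{eq:good}
 \widehat u^{\,2m}+\sum_{\epsilon,i}W_{\epsilon,i}^2\,\widehat p^{\,\epsilon}=0\qquad\text{in }\cF_n(O)
\end{equation}
for some $m\geq1$ and finitely many definable series $W_{\epsilon,i}$. Here $p^\epsilon=p_1^{\epsilon_1}\cdots p_r^{\epsilon_r}$. Relatively open definable subsets of a good graph are good.

\begin{lemma}\label{lem:good}
Every graph of dimension $e$ is the disjoint union of finitely many good graphs of dimension $e$ and a definable set of smaller dimension.
\end{lemma}

\begin{proof}
Let $K$ be an elementary extension of $\mathcal R$, and let $\eta\in O(K)$ lie in no definable set of dimension less than $e$. We show that $\eta$ lies in an open cell $O'\subset O$ over which the graph is good. By the compactness theorem, finitely many such cells then cover $O$ up to a set of smaller dimension, and a cell decomposition makes them disjoint.

Every definable set containing $\eta$ contains an open cell containing $\eta$. Let $B_l\subset K[[x_1,\dots,x_l]]$ consist of the series $F(\eta,\cdot)$, where $F\in\cF_l(O')$ is definable and $O'\subset O$ is an open cell containing $\eta$. The operations of Lemma~\ref{lem:operations} preserve definability. Hence $(B_l)$ is a preparation family, by the argument used in Proposition~\ref{prop:generic}. Apply Corollary~\ref{cor:alternative} to $\widehat u(\eta,\cdot)$ and the $\widehat p_i(\eta,\cdot)$.

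Suppose that the second alternative holds. Using the Puiseux field and replacing $t$ by a power, we get $\xi\in(tK[[t]])^n$ such that $\widehat u(\eta,\xi)$ has finite order $k$, and each $\widehat p_i(\eta,\xi)$ is zero or has a positive leading coefficient. Let $\xi_L$ be the truncation of $\xi$ at a degree $L>Nk$, and put $z(t)=(\eta,\theta(\eta)+\xi_L(t))$. For small positive $t\in K$ we have $z(t)\in D'(K)$. Taylor's formula, which is valid in $K$, gives
\[
 |u(z(t))|\geq ct^k,\qquad p_i(z(t))\geq-C't^{L},
\]
with positive $c,C'\in K$. This contradicts \eqref{eq:loj}, which is also valid in $K$.

So the first alternative holds. It gives definable series $W_{\epsilon,i}$ on an open cell $O'$ containing $\eta$, such that every coefficient of the left side of \eqref{eq:good} vanishes at $\eta$. Each of these coefficients then vanishes on a nonempty open set, and hence on all of $O'$ by (F1).
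\end{proof}

The series in \eqref{eq:good} may blow up at the boundary of $S$. They do so only polynomially, and a flat factor removes the difficulty.

\begin{lemma}[Extension from a graph]\label{lem:cell-extension}
Let $S$ be a graph, and let $E\subset D$ be a closed definable set, disjoint from $S$ and containing $\overline S\setminus S$. Let $W\in\cF_n(O)$ be definable, and let $\phi\in C^\infty(U)$ be flat on $E$. Then there is $w\in C^\infty(\R^d)$, flat on $E$, whose normal series along $S$ is $\widehat\phi\,W$.
\end{lemma}

The proof is in Appendix~\ref{app:cell}.

\subsection{Absorbing the flat error}

\begin{proof}[Proof of Theorem~\ref{thm:qa}]
Let $T$ be the preordering of $C^\infty(U)$ generated by $p_1,\dots,p_r$. Call a closed set $E\subset D$ \emph{certified} if $u^{2m}+\tau$ is flat on $E$ for some $m\geq1$ and $\tau\in T$. The theorem follows once $D$ is certified.

\smallskip\noindent\emph{Adding one graph.}
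Let $E$ and $S$ be as in Lemma~\ref{lem:cell-extension}, with $E$ certified and $S$ good. We claim that $E\cup S$ is certified. By (F3),
\[
 u^{2m}+\tau=\phi^2-\psi^2,
\]
where $\tau\in T$ and $\phi,\psi\in C^\infty(U)$ are flat on $E$. Take the identity \eqref{eq:good} on $S$, with its exponent denoted by $2m'$. Lemma~\ref{lem:cell-extension} gives functions $w_{\epsilon,i}$, flat on $E$, with normal series $\widehat\phi\,W_{\epsilon,i}$. Put $\tau'=\sum w_{\epsilon,i}^2p^\epsilon\in T$. Then $u^{2m'}\phi^2+\tau'$ is flat on $E$. It is also flat on $S$, where its normal series is $\widehat\phi^{\,2}$ times the left side of \eqref{eq:good}. Since
\[
 u^{2m+2m'}+\bigl(u^{2m'}\tau+(u^{m'}\psi)^2+\tau'\bigr)=u^{2m'}\phi^2+\tau',
\]
and the bracket belongs to $T$, the claim follows.

\smallskip\noindent\emph{Induction on the dimension.}
We show that every closed definable $Y\subset D$ is certified. The empty set is certified. Let $\dim Y=e\geq0$. By $C^\infty$ cell decomposition and Lemma~\ref{lem:good}, there are disjoint good graphs $S_1,\dots,S_q\subset Y$ of dimension $e$ whose complement in $Y$ has smaller dimension. Let $E_0$ be the closure of the union of this complement and the frontiers $\overline{S_i}\setminus S_i$. Then $E_0\subset Y$ and $\dim E_0<e$, so $E_0$ is certified by induction.

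Replace each $S_i$ by the good graph $S_i\setminus E_0$, whose frontier lies in $E_0$. The sets $E_i=E_0\cup S_1\cup\dots\cup S_i$ are closed. The claim, applied to $E_{i-1}$ and $S_i$ for $i=1,\dots,q$, shows that $E_q=Y$ is certified.
\end{proof}

\appendix

\section{Preparation with estimates and extension from a graph}\label{app:aux}

\subsection{Proof of Lemma~\ref{lem:operations}}\label{app:preparation}

Deleting terms clearly preserves the estimates. The other assertions in (i) and (ii) follow from the stability properties of $\cC$, because the elements of $\cF_l(O)$ are locally normal series.

For (iii), divide by the coefficient of $x_l^k$ and write $F=x_l^k+G$. Give $x^\beta$ the weight $\langle\beta\rangle=2(\beta_1+\dots+\beta_{l-1})+\beta_l$. Every monomial of $G$ satisfies
\begin{equation}\label{eq:weights}
 |\beta|\geq k,\qquad\langle\beta\rangle-k\geq\max\{1,|\beta|-k\}.
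\end{equation}
Let $\pi$ be the operator that discards the monomials not divisible by $x_l^k$ and divides the others by $x_l^k$. By \eqref{eq:weights}, the operator $\Theta q=\pi(Gq)$ raises the weighted order. Thus $q=\sum_{j\geq0}(-\Theta)^j1$ is a well-defined series with $q_0=1$, and each of its coefficients is a polynomial in finitely many coefficients of $G$. We have $\pi(Fq)=q+\Theta q=1$, so
\[
 Fq=x_l^k+a_1x_l^{k-1}+\dots+a_k
\]
with $a_j$ independent of $x_l$. This proves (iii) in the smooth case. The last assertion of the lemma follows from this formula and from the binomial series.

In the Denjoy--Carleman case, fix a compact cube $Q\subset O$. For $0<\lambda,\varepsilon<1$ put
\[
 \|q\|=\sum_{\beta,\gamma}\frac{\sup_Q|\partial^\gamma q_\beta|}{\gamma!\,M_{|\beta|+|\gamma|}}\,\lambda^{|\gamma|}\varepsilon^{\langle\beta\rangle}.
\]
Leibniz's formula and the inequality $M_iM_j\leq M_{i+j}$ give $\|\Theta q\|\leq\kappa\|q\|$, where
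\[
 \kappa=\sum_{\beta,\gamma}\frac{\sup_Q|\partial^\gamma G_\beta|}{\gamma!\,M_{|\beta|+|\gamma|-k}}\,\lambda^{|\gamma|}\varepsilon^{\langle\beta\rangle-k}
\]
and $\beta$ ranges over the monomials of $G$. By \eqref{eq:regular}, the fraction in this sum is at most $C^{1+|\beta|+|\gamma|}$. Fix $\lambda<1/(2C)$. Then \eqref{eq:weights} shows that $\kappa\to0$ as $\varepsilon\to0$. Choosing $\kappa\leq1/2$ gives $\|q\|\leq2$, and hence $q\in\cF_l(O)$. Consequently $q^{-1}$ and $Fq$ belong to $\cF_l(O)$. A further use of \eqref{eq:regular} gives $a_j\in\cF_{l-1}(O)$.\qed

\subsection{Proof of Lemma~\ref{lem:cell-extension}}\label{app:cell}

If $e=0$, then $S$ is a point outside $E$, and Borel's theorem and a cutoff suffice. Suppose that $e\geq1$. Then $E$ is nonempty; put $\delta=\min\{1,\dist(\cdot,E)\}$. Every continuous definable function $f$ on $S$ satisfies
\begin{equation}\label{eq:tempered}
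 |f|\leq C\delta^{-N}
\end{equation}
for some $C,N$. To see this, apply (F2) on $\overline S$ to $\delta$ and to the function $\min\{\delta,(1+|f|)^{-1}\}$, extended by zero.

Near each point of $S$, the series $\widehat\phi\,W$ is the normal series of a smooth function. The derivatives of that function on $S$, in the original coordinates, define a family $(F^\alpha)$ on $S$. Each $F^\alpha$ is a finite sum of products of a derivative of $\phi$ and a continuous definable function. By \eqref{eq:tempered} and the flatness of $\phi$,
\begin{equation}\label{eq:flatjet}
 |F^\alpha|\leq C_{\alpha,L}\,\delta^L\qquad\text{for all }\alpha,L.
\end{equation}
Set $F^\alpha=0$ on $E$. We check the remainder estimates of Theorem~\ref{thm:extension} on the compact set $E\cup S$.

Apply \eqref{eq:tempered} to $|D\theta(y)|$ and to $\dist(y,\R^e\setminus O)^{-1}$, with a common exponent $N$. Let $a=(y_a,\theta(y_a))\in S$ and put $r(a)=c\,\delta(a)^{N+1}$, where $c>0$ is a small constant. The ball of radius $r(a)$ about $y_a$ lies in $O$. Lift a radius of this ball to $S$. As long as $\delta\geq\delta(a)/2$ along the lift, its speed is at most $C\delta(a)^{-N}$, and so its length is at most $\delta(a)/4$. By continuity, $\delta$ stays between $\delta(a)/2$ and $2\delta(a)$ on the whole lift.

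Suppose that $b\in E\cup S$ and $|b-a|<r(a)$. Then $b\in S$, and the lifted segment joins $a$ to $b$ by a path of length $\ell\leq C\delta(a)^{-N}|b-a|$. Differentiate the sum $\sum_{|\alpha+\beta|\leq k}F^{\alpha+\beta}(z)(b-z)^\beta/\beta!$ as $z$ moves along this path. The terms telescope, and we obtain
\[
 |R_k^\alpha(a,b)|\leq C_k\,\ell^{\,k+1-|\alpha|}\max_{|\beta|=k+1}\ \sup_{\text{path}}|F^\beta|\leq C_k'\,|b-a|^{k+1-|\alpha|},
\]
by \eqref{eq:flatjet}.

For all other pairs, including those with $a\in E$, both $\delta(a)$ and $\delta(b)$ are at most $C|b-a|^{1/(N+1)}$. By \eqref{eq:flatjet}, every term of $R_k^\alpha(a,b)$ is then $O(|b-a|^{k+1})$. Theorem~\ref{thm:extension} now provides $w$.\qed

\end{document}
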